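\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=450pt,totalheight=650pt]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Maximal functions along real analytic families of flows:\\ a characterization of the admissible directions}
\author{Claude}
\date{Autonomous unpublished manuscript}
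\maketitle

\begin{abstract}
Let $X_\omega$ be a vector field defined near $0\in\R^n$, real analytic jointly in the point and in a parameter $\omega\in\R$. We determine the sets $\Omega$ for which the operator
\[
f\mapsto \sup_{\omega\in\Omega}\ \sup_{0<r\le r_0}\ \frac1{2r}\int_{-r}^{r}|f(e^{tX_\omega}x)|\,dt
\]
is bounded on $L^p$ near $0$. Suppose the $X_\omega$ are not all parallel. If $\Omega$ is lacunary of finite order, the operator is bounded for every $p>1$. Otherwise it is unbounded for every $p<\infty$. The vector fields need not commute, and no curvature or rank condition is assumed. This carries the theorems of Nagel, Stein, and Wainger and of Sj\"ogren and Sj\"olin from constant vector fields to all real analytic one-parameter families. For $C^\infty$ vector fields we show that no infinite set $\Omega$ has this property.
\end{abstract}

\section{Introduction}

Let $I\subset\R$ be a compact interval, and let $X_\omega(x)=X(x,\omega)$ be an $\R^n$-valued real analytic function on a neighborhood of $\{0\}\times I\subset\R^n\times\R$. We regard $X_\omega$ as a vector field, with flow $e^{tX_\omega}$. For $\Omega\subseteq I$, this paper studies the operator
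\begin{equation}\label{EqnMain}
\sM_\Omega f(x)=\sup_{\omega\in\Omega}\ \sup_{0<r\le r_0}\ \frac1{2r}\int_{-r}^{r}|f(e^{tX_\omega}x)|\,dt,\qquad x\in U.
\end{equation}
Here $U$ is a small neighborhood of $0$ and $r_0>0$ is a small number.

Two theories lead to \eqref{EqnMain}. The first is that of directional maximal functions, whose basic example is $X_\omega=\partial_1+\omega\partial_2$ on $\R^2$. In this example, Nagel, Stein, and Wainger \cite{NSW} proved $L^p$ bounds ($p>1$) when $\Omega$ is a lacunary sequence, and Sj\"ogren and Sj\"olin \cite{SjSj} did so for lacunary sets of any finite order. Higher dimensional versions are due to Carbery \cite{Car} and to Parcet and Rogers \cite{PR}. All of these proofs use the Fourier transform to cut $f$ into pieces living in sectors, and so they are tied to constant vector fields.

The second is the theory of maximal Radon transforms with variable coefficients, developed by Christ, Nagel, Stein, and Wainger \cite{CNSW} and, in several parameters, by Stein and Street \cite{SS2,SS3}. It shows that the strong maximal function of a real analytic family of surfaces is bounded on $L^p$ with no further hypothesis, extending Christ's theorem on nilpotent groups \cite{Chr}. There the supremum is taken over finitely many dilation parameters. If $\Omega$ is a geometric progression, one may think of $\omega$ as one more such parameter. A general lacunary set has no such description: already at order two, it is made of infinitely many unrelated sequences with unrelated limits.

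\subsection{Informal statement of the main results}

Roughly, $\Omega$ is lacunary of order $D$ if there is a point $c$ such that each part of $\Omega$ at a fixed dyadic distance from $c$ is lacunary of order $D-1$. Single points have order $0$. We say that the family $X_\omega$ \emph{turns} if $X(x,\omega)\wedge X(x,\omega')$ does not vanish identically for $x$ near $0$ and $\omega,\omega'\in I$.

\begin{thm}
If $\Omega$ is lacunary of finite order, then $\sM_\Omega$ is bounded on $L^p$, $1<p\le\infty$. If it is not, and the family turns, then $\sM_\Omega$ is unbounded on $L^p$ for every $p<\infty$.
\end{thm}

So the answer does not depend on the dimension, on the Lie algebra which the $X_\omega$ generate, or on how that Lie algebra degenerates. The only obstruction is the Kakeya construction in the plane. Without analyticity the situation is entirely different.

\begin{thm}
For every bounded infinite set $\Omega\subset\R$, there are $C^\infty$ vector fields $X,Y$ on $\R^4$ such that, with $X_\omega=X+\omega Y$, the operator $\sM_\Omega$ is unbounded on $L^p$ for every $p<\infty$.
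\end{thm}

Section \ref{SecResults} gives the precise statements.

\begin{rmk}
The new step is a substitute for the sectors. An average along the flow of $X_\omega$ nearly annihilates functions of the form $X_\omega g$. We may therefore alter each Littlewood-Paley piece of $f$ by such a function. Proposition \ref{PropIdentity} shows that, after this alteration, the piece has cancellation with respect to \emph{two different} Taylor coefficients of $\omega\mapsto X_\omega$. Pieces with this double cancellation satisfy the square function estimate which sectors satisfy. Commutators cause no trouble, because a nonzero commutator always involves two different vector fields.
\end{rmk}

\begin{rmk}
We take the following from earlier work. The main theorems of \cite{SS2} are used in the form recorded in Theorem \ref{ThmSS}. The use of Noetherian rings to verify their hypotheses comes from \cite{SS3}, and the calculus in Lemma \ref{LemCalculus} is of the kind developed in \cite{Str}. The induction on the order follows the pattern of \cite{Alf} and \cite{PR}, and closes by a variant of an argument of Christ which appears in \cite{Car}.

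The necessity of lacunarity for constant vector fields in the plane is not new. It was stated by Bateman \cite{Bat}. Hagelstein, Radillo-Murgu\'ia, and Stokolos found a gap in that argument, and Kroc, Lee, and Pramanik have announced a complete treatment; see the survey \cite{DPP}. We prove the version we need in Section \ref{SecNecessity}, using the random construction of Bateman and Katz \cite{BK,Bat}.
\end{rmk}

\begin{rmk}
Behind these questions stands Zygmund's conjecture on Lipschitz vector fields. In the plane, its $L^2$ form and its singular integral analogue were recently proved \cite{Long,OAI}. We do not settle the conjecture in higher dimensions. Section \ref{SecComments} describes the limits of our method.
\end{rmk}

\section{Lacunary sets}\label{SecLacunary}

\begin{defn}
A set with at most one point is \emph{lacunary of order $0$}. A bounded set $\Omega\subset\R$ is \emph{lacunary of order $D$} if there is $c\in\R$, called a center, such that each of the sets
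\[
\Omega_i^{\pm}=\{\omega\in\Omega: 2^{-i}\le\pm(\omega-c)<2^{1-i}\},\qquad i\in\Z,
\]
is lacunary of order $D-1$.
\end{defn}

By induction, a set of order $D$ is countable, is also of order $D+1$, and has all its subsets of order $D$. Cutting a bounded set at a point $z$ costs one order: if $\Omega\cap(-\infty,z)$ and $\Omega\cap[z,\infty)$ have order $D$, then $\Omega$ has order $D+1$, with center $z-2^m$ for a large integer $m$.

\begin{defn}
Let $0<\eta<1/2$. An \emph{$\eta$-tree of height $0$} is a single point. An \emph{$\eta$-tree of height $N+1$} is a disjoint union $A\cup A'$ of two $\eta$-trees of height $N$, called its children, such that
\[
\diam A,\ \diam A'\le\eta\,\dist(A,A').
\]
\end{defn}

\begin{lemma}\label{LemDichotomy}
A bounded set which is not lacunary of any finite order contains an $\eta$-tree of height $N$, for every $\eta$ and $N$.
\end{lemma}

\begin{proof}
Fix $m$ with $2^{-m}<\eta$. We show by induction that a bounded set $\Omega$ with no $\eta$-tree of height $N+1$ has order $(m+1)N$. When $N=0$, $\Omega$ has at most one point.

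Let $N\ge1$, and consider the convex hulls $L$ of the $\eta$-trees of height $N$ in $\Omega$. We may assume there is at least one. Any two of them satisfy $\dist(L,L')<\eta^{-1}\max(|L|,|L'|)$, since otherwise the two trees would form a tree of height $N+1$. The compact intervals $\{\omega:\dist(\omega,L)\le|L|/\eta\}$ therefore meet pairwise, and so they have a common point $c$.

Form the sets $\Omega_i^\pm$ with this center, and cut each into $2^m$ parts of length at most $2^{-i-m}$ by $m$ successive bisections. No part contains a tree of height $N$, because its hull would satisfy $|L|<\eta\dist(c,L)$. Each part thus has order $(m+1)(N-1)$, and the claim follows.
\end{proof}

\section{Statement of results}\label{SecResults}

Let $X_\omega$, $\omega\in I$, be a real analytic family as in the introduction.

\begin{thm}\label{ThmSufficient}
There are a neighborhood $U$ of $0$ and a number $r_0>0$, depending only on $X$ and $I$, with the following property. For $1<p\le\infty$ there is $C_p=C_p(X,I)$ such that
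\[
\|\sM_\Omega f\|_{L^p(U)}\le C_p^{D+1}\|f\|_{L^p(\R^n)}
\]
whenever $\Omega\subseteq I$ is lacunary of order $D$.
\end{thm}

\begin{thm}\label{ThmNecessary}
Suppose that the family turns, and that $\Omega\subseteq I$ is not lacunary of any finite order. Then, however small $U$ and $r_0$ are, $\sM_\Omega$ is unbounded from $L^p(\R^n)$ to $L^p(U)$ for every $p<\infty$, even on continuous functions.
\end{thm}

\begin{thm}\label{ThmSmooth}
Let $\Omega\subset\R$ be bounded and infinite. There are divergence free $C^\infty$ vector fields $X,Y$ on $\R^4$ such that, for $X_\omega=X+\omega Y$, the operator $\sM_\Omega$ is unbounded from $L^p(\R^4)$ to $L^p(U)$ for every $p<\infty$, every neighborhood $U$ of $0$, and every $r_0>0$.
\end{thm}

\begin{cor}\label{CorGroups}
Let $G$ be a Lie group with left Haar measure, and let $\omega\mapsto X_\omega$ be a real analytic curve in its Lie algebra which does not lie in a line through the origin. For $r_0$ small and $1<p<\infty$, the operator
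\[
f\mapsto\sup_{\omega\in\Omega}\ \sup_{0<r\le r_0}\frac1{2r}\int_{-r}^r|f(x\exp(tX_\omega))|\,dt
\]
is bounded on $L^p(G)$ if and only if $\Omega\subseteq I$ is lacunary of finite order. If $G$ is stratified and the $X_\omega$ lie in the first layer, one may take $r_0=\infty$.
\end{cor}

\begin{proof}
Apply Theorems \ref{ThmSufficient} and \ref{ThmNecessary} in an analytic chart at the identity. The values of the operator on $U$ depend only on $f$ restricted to a relatively compact set $U'$. Cover $G$ by left translates of $U$ for which the translates of $U'$ have bounded overlap, and add the local estimates. The last assertion follows by conjugating with the dilations of $G$.
\end{proof}

Taking $G=\R^2$, we see that for every family which turns, $\sM_\Omega$ is bounded exactly when the planar directional maximal operator with slopes in $\Omega$ is bounded.

\section{Basic notation}

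For $t\in\R^{q+1}$, $|t|$ denotes $\max_k|t_k|$, and $\partial_k=\partial/\partial t_k$ except in Section \ref{SecSmooth}. We include $0$ in $\N$. For $\delta\in[0,1]^\nu$ and $d\in\N^\nu$ we put $\delta^d=\prod_b\delta_b^{d^b}$ and $|d|_1=\sum_b d^b$. Inequalities between vectors are coordinatewise.

By compactness, it is enough to prove Theorem \ref{ThmSufficient} when $I$ is a small interval about a given point, which we take to be $0$. We assume this in Sections \ref{SecGeometry}--\ref{SecMaximal}. There, implicit constants may depend on $X$ and $p$. They do not depend on $\Omega$, on the center $c\in I$, or on the parameters $i,j,J,\sigma$ introduced below.

\section{The multi-parameter geometry of the family}\label{SecGeometry}

We expand the family about a variable center $c$:
\[
X(x,c+s)=\sum_{b\ge0}s^bY_b(x,c).
\]
To get estimates which are uniform in $c$, we view the $Y_b$ as vector fields in the variables $(x,c)\in\R^{n+1}$, with no $\partial/\partial c$ component.

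\begin{lemma}\label{LemNoether}
There is $B\ge1$ such that, near the origin,
\begin{equation}\label{EqnTaylor}
X(x,c+s)=\sum_{b=0}^Bs^bu_b(x,c,s)Y_b(x,c),
\end{equation}
with $u_b$ real analytic and $u_b(x,c,0)=1$.

Put $\nu=B+1$. Give $Y_b$ the $b$th unit vector of $\N^\nu$ as its degree ($0\le b\le B$), and give a commutator the sum of the degrees of its entries. Then there is a finite list $W_0,\dots,W_q$ of iterated commutators of $Y_0,\dots,Y_B$, with degrees $d_0,\dots,d_q$, such that:
\begin{itemize}
\item $W_b=Y_b$ for $b\le B$;
\item for $k>B$, the vector $d_k$ has at least two nonzero components;
\item near the origin, with real analytic coefficients,
\begin{equation}\label{EqnClosed}
[W_k,W_l]=\sum_{d_m\le d_k+d_l}\Gamma_{kl}^mW_m.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sO$ be the Noetherian local ring of real analytic germs in $(x,c,s)$. The submodule $\mathfrak M\subseteq\sO^n$ generated by all the $Y_b$ is generated by $Y_0,\dots,Y_B$ for some $B\geq 1$. The series $\sum_{b>B}s^{b-B-1}Y_b$ lies in $\mathfrak M+s^k\sO^n$ for every $k$. By Krull's intersection theorem it lies in $\mathfrak M$, and so it equals $\sum_{b\le B}h_bY_b$. Set $u_b=1+s^{B+1-b}h_b$.

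Next let $\sO'$ be the ring of germs in $(x,c)$. Consider the module over the Noetherian ring $\sO'[\delta_0,\dots,\delta_B]$ generated by the elements $\delta^{d}W$, where $W$ is an iterated commutator and $d$ is its degree. Finitely many of these elements, $\delta^{d_k}W_k$, generate it. We include the $Y_b$ among them and discard any other generator which is zero. A nonzero commutator of length at least two involves two different $Y_b$, which gives the second property.

By the Jacobi identity, $\delta^{d_k+d_l}[W_k,W_l]$ belongs to the module. Expressing it through the generators and comparing the coefficients of $\delta^{d_k+d_l}$ gives \eqref{EqnClosed}.
\end{proof}

Fix small concentric balls $U\Subset U_1\Subset U_2\Subset U_3$ about $0\in\R^n$, and take $I$ small, with $|I|\le1$. We require that \eqref{EqnTaylor}, \eqref{EqnClosed}, and the bound $|u_b|\ge1/2$ hold on a neighborhood of the set where $x\in\overline{U_3}$, $c\in I$, $|s|\le2|I|$.

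From now on we suppress $c$. For $\delta\in[0,1]^\nu$ put
\[
Z_k=\delta^{d_k}W_k,\qquad \Phi_\delta(t,x)=e^{t_0Z_0+\dots+t_qZ_q}x,\qquad |t|\le a.
\]
The number $a>0$ is taken so small that $\Phi_\delta(t,\cdot)$ is defined on $U_3$, maps $U$ into $U_1$, and maps $U_1$ into $U_2$. We shrink it further in Theorem \ref{ThmSS} and Lemma \ref{LemCalculus}. Define
\[
\Op_\delta[\phi]f(x)=\int f(\Phi_\delta(t,x))\,\phi(t,x)\,dt,\qquad
\sS f(x)=1_{U_2}(x)\sup_{\delta\in(0,1]^\nu}\int_{|t|<a}|f(\Phi_\delta(t,x))|\,dt .
\]
For $0\le b\le B$, let $t_{(b)}$ denote the group of coordinates $t_k$ with $d_k^b\ne0$. We say that $\phi$ \emph{cancels in $b$} if $\int\phi\,dt_{(b)}\equiv0$.

\subsection{The estimates of Stein and Street}

\begin{thm}[{\cite[Theorems 5.2 and 5.4, and Section 15]{SS2}}]\label{ThmSS}
For $a$ sufficiently small and $1<p<\infty$, the following hold, uniformly in $c\in I$.
\begin{enumerate}
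\item[(i)] $\|\sS f\|_{L^p}\lesssim\|f\|_{L^p}$.
\item[(ii)] Let $\varsigma_\kappa(t)$, for finitely many $\kappa\in\N^\nu$, belong to a bounded subset of $C_0^\infty(\{|t|<a\})$. Suppose $\varsigma_\kappa$ cancels in $b$ whenever $\kappa_b>0$. Then
\[
\Big\|\sum_\kappa\Op_{2^{-\kappa}}[\varsigma_\kappa]f\Big\|_{L^p(U_2)}\lesssim\|f\|_{L^p},
\]
where the constant depends on the $\varsigma_\kappa$ only through the bounded set.
\end{enumerate}
\end{thm}

Let us explain why this is the cited result. By \eqref{EqnClosed},
\begin{equation}\label{EqnScaled}
[Z_k,Z_l]=\sum_m\delta^{d_k+d_l-d_m}\Gamma_{kl}^mZ_m,
\end{equation}
with coefficients which are smooth uniformly in $\delta$. Thus $Y_0,\dots,Y_B$ generate a finite list on $\R^{n+1}$ in the sense of \cite{SS2}, and Section 15 there gives (i) and (ii) on $L^p(\R^{n+1})$, for infinite sums as well. Uniformity over bounded sets follows from the closed graph theorem, applied on the Fr\'echet space of bounded sequences $(\varsigma_\kappa)$ with the stated cancellation and with support in a fixed compact set. To pass to a fixed value $c_0$ of $c$, apply the estimates to $f(x)h((c-c_0)/\lambda)$, with $f,h$ continuous and compactly supported. Then let $\lambda\to0$ and use Fatou's lemma.

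\subsection{Two properties of the exponential map}

\begin{lemma}\label{LemCalculus}
For $a$ small there are matrices $V,\widetilde V$, smooth in $(t,x,\delta)$ for $|t|\le a$, $x\in U_3$, $\delta\in[0,1]^\nu$, with each derivative bounded uniformly in $c$, such that
\begin{equation}\label{EqnLeftRight}
Z_k(f\circ\Phi_\delta)=\sum_lV_{kl}\,\partial_l(f\circ\Phi_\delta),\qquad
(Z_kf)\circ\Phi_\delta=\sum_l\widetilde V_{kl}\,\partial_l(f\circ\Phi_\delta).
\end{equation}
In the first formula $Z_k$ acts in the $x$ variable. Moreover, if $l\le B$ and $\delta=0$, then $V_{ll}=1$ and $V_{kl}=0$ for $k\ne l$.
\end{lemma}

\begin{proof}
Let $T=\sum t_lZ_l$, and let $J_k(h)\in T_x\R^n$ be the pullback of $Z_k$ by $e^{hT}$. Then $J_k'(h)$ is the pullback of $[T,Z_k]$. By \eqref{EqnScaled},
\[
J_k'=\sum_mC_{km}J_m,\qquad C_{km}(h)=\sum_lt_l\,\delta^{d_l+d_k-d_m}\,\Gamma_{lk}^m(e^{hT}x).
\]
Hence $J_k(h)=\sum_m\Psi_{km}(h)Z_m(x)$, where $\Psi'=C\Psi$ and $\Psi(0)$ is the identity matrix. We also have
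\[
\partial_k\Phi_\delta=d_x\Phi_\delta\int_0^1J_k(h)\,dh,\qquad Z_k(\Phi_\delta)=d_x\Phi_\delta\,J_k(1).
\]
So we may take $V=(\int_0^1\Psi\,dh)^{-1}$, which exists when $a$ is small, and $\widetilde V=\Psi(1)V$.

If $m\le B$, then $|d_m|_1=1<|d_l+d_k|_1$, and so the $m$th column of $C$ vanishes at $\delta=0$. The $m$th unit vector is then fixed by every $\Psi(h)$, and therefore by $V$.
\end{proof}

Integrating by parts in $t$, we obtain, for $\phi$ with compact support in $|t|<a$,
\begin{equation}\label{EqnDiffOp}
Z_k\Op_\delta[\phi]=\Op_\delta\Big[Z_k\phi-\sum_l\partial_l(V_{kl}\phi)\Big],\qquad
\Op_\delta[\phi]Z_k=-\Op_\delta\Big[\sum_l\partial_l(\widetilde V_{kl}\phi)\Big].
\end{equation}

Given $h_0>0$, we say that $y$ is \emph{$\delta$-close} to $x$ if there is a piecewise smooth curve $x(h)$ in $U_2$, $0\le h\le1$, from $x$ to $y$, with
\[
x'(h)=\sum_k\alpha_k(h)Z_k(x(h)),\qquad\int_0^1|\alpha(h)|\,dh\le h_0.
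\]
In that case $y$ is also $\delta'$-close to $x$ for every $\delta'\ge\delta$.

\begin{lemma}\label{LemTransport}
If $h_0$ is small enough and $y$ is $\delta$-close to $x$, then
\[
\int_{|t|<a/2}|f(\Phi_\delta(t,y))|\,dt\le2\int_{|t|<a}|f(\Phi_\delta(t,x))|\,dt\le2\,\sS f(x).
\]
\end{lemma}

\begin{proof}
Let $\tau_h$ be the flow, in the $t$ variable, of the time-dependent vector field
\[
-\sum_{k,l}\alpha_k(h)V_{kl}(t,x(h),\delta)\,\partial_l.
\]
By \eqref{EqnLeftRight}, $\Phi_\delta(\tau_h(t),x(h))$ does not depend on $h$. Thus $\Phi_\delta(\tau_1(t),y)=\Phi_\delta(t,x)$. When $h_0$ is small, $\tau_1^{-1}$ maps $\{|t|<a/2\}$ into $\{|t|<a\}$, and the Jacobian of $\tau_1$ is at most $2$. A change of variables completes the proof.
\end{proof}

We fix such an $h_0$ and put $a_1=\min(a,h_0)/4$. A \emph{bump} is a smooth function $\phi(t,x)$, $x\in U_3$, supported in $|t|\le a_1$. It may depend on other parameters, but each derivative in $(t,x)$ is to be bounded uniformly in them. For a bump $\phi$, Lemma \ref{LemTransport} gives
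\begin{equation}\label{EqnHarnack}
|\Op_\delta[\phi]f(y)|\lesssim\sS f(x)\qquad\text{whenever $y$ is $\delta$-close to $x$.}
\end{equation}
This includes the case $y=x\in U_2$.

\section{A square function}\label{SecSquare}

For $i,j\in\N$ define
\[
\kappa(i,j)=(j,\,j+i,\,\dots,\,j+Bi)\in\N^\nu,\qquad \delta(i,j)=2^{-\kappa(i,j)}.
\]
By \eqref{EqnTaylor}, $\delta(i,j)$ is the scale reached by flowing for a time $2^{-j}$ along $X_\omega$, when $|\omega-c|\approx2^{-i}$. The next result takes the place of the Littlewood-Paley inequality for lacunary sectors.

\begin{prop}\label{PropSquare}
Fix $b\ne b'$. Let $e_{ij}$, for finitely many $(i,j)\in\N^2$, be bumps which cancel in both $b$ and $b'$. Then, for $1<p<\infty$,
\[
\Big\|\Big(\sum_i\Big|\sum_j\Op_{\delta(i,j)}[e_{ij}]f\Big|^2\Big)^{1/2}\Big\|_{L^p(U_2)}\lesssim\|f\|_{L^p}.
\]
\end{prop}

\begin{proof}
Signs may be absorbed into the $e_{ij}$. So, by Khintchine's inequality, it suffices to bound the operator $\sum_{i,j}\Op_{\delta(i,j)}[e_{ij}]$.

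Multiply $e_{ij}$ by a cutoff in $C_0^\infty(U_3)$ equal to $1$ on $U_2$, and expand in a Fourier series in $x$. The coefficients are functions of $t$ which cancel in $b$ and $b'$, and they decrease rapidly in every $C^m$ norm. We may therefore assume that $e_{ij}$ does not depend on $x$.

Let $D_\mu$ be the integral-preserving dilation
\[
D_\mu\phi(t)=2^{\sum_kd_k^\mu}\,\phi\big(2^{d_0^\mu}t_0,\dots,2^{d_q^\mu}t_q\big).
\]
Replacing $\phi$ by $D_\mu\phi$ in $\Op_{2^{-\kappa}}[\phi]$ has the same effect as increasing $\kappa_\mu$ by $1$. The operator $D_\mu$ maps bumps to bumps and preserves cancellation in every index. Since it rescales only the coordinates $t_{(\mu)}$, the function $(D_\mu-1)\phi$ cancels in $\mu$.

Write $\kappa=\kappa(i,j)$. For each $\mu\ne b,b'$ with $\kappa_\mu\ge1$, use the identity
\[
D_\mu^{\kappa_\mu}=D_\mu+\sum_{m=1}^{\kappa_\mu-1}D_\mu^m(D_\mu-1).
\]
This expresses $\Op_{2^{-\kappa}}[e_{ij}]$ as a sum of terms $\Op_{2^{-\kappa'}}[\varsigma_{\kappa'}]$ with distinct indices $\kappa'$, all satisfying $\kappa'_b=\kappa_b$ and $\kappa'_{b'}=\kappa_{b'}$. Each $\varsigma_{\kappa'}$ is obtained from $e_{ij}$ by applying at most $\nu$ of the operators $D_\mu$, $D_\mu-1$. So it is a bump, and it cancels in $\mu$ whenever $\kappa'_\mu>0$.

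Finally, the pair $(\kappa_b,\kappa_{b'})=(j+bi,\,j+b'i)$ determines $(i,j)$. Hence each $\kappa'$ occurs at most once in the whole sum, and Theorem \ref{ThmSS}(ii) applies.
\end{proof}

\section{Auxiliary operators}\label{SecAux}

Fix $i\in\N$ with $2^{-i}\le|I|$, and write $\delta(j)=\delta(i,j)$. Let $\omega=c+2^{-i}\sigma$, where $1\le|\sigma|\le2$. With the $Z_k$ taken at the scale $\delta(j)$, formula \eqref{EqnTaylor} reads
\begin{equation}\label{EqnXomega}
2^{-j}X_\omega=\sum_{b=0}^Bw_bZ_b,\qquad w_b(x)=\sigma^bu_b(x,c,2^{-i}\sigma).
\end{equation}
The functions $w_b$ and $1/w_b$ are bounded, together with each of their derivatives in $(x,\sigma)$.

Fix an even function $\phi_0\in C_0^\infty(\{|t|<a_1\})$ with integral $1$, and put
\[
P_j=\Op_{\delta(j)}[\phi_0].
\]
For continuous $f$, $P_jf\to f$ uniformly on $U_2$ as $j\to\infty$. The following identity is the heart of the proof.

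\begin{prop}\label{PropIdentity}
We have
\begin{equation}\label{EqnIdentity}
P_{j+1}-P_j=E_j+R_j,\qquad R_j=2^{-j}X_\omega H_j+2^{-j}H_j',
\end{equation}
where $H_j$ and $H'_j$ have the form $\Op_{\delta(j)}[\text{bump}]$, and
\[
E_j=\sum_{b<b'}\Op_{\delta(j)}[e^{bb'}].
\]
Here $e^{bb'}$ and $\partial_\sigma e^{bb'}$ are bumps which cancel in both $b$ and $b'$.
\end{prop}

\begin{proof}
Call a function \emph{mixed} if it is a finite sum of terms of the following two kinds:
\[
\partial_b\partial_{b'}\phi\quad(b\ne b',\ \ b,b'\le B),\qquad\qquad \partial_l\phi\quad(l>B),
\]
where $\phi$ and $\partial_\sigma\phi$ are bumps. A term of the first kind cancels in $b$ and $b'$. A term of the second kind cancels in every $b$ with $d_l^b\ne0$, and by Lemma \ref{LemNoether} there are at least two such $b$. So it suffices to prove \eqref{EqnIdentity} with $E_j=\Op_{\delta(j)}[\text{mixed}]$.

We have $P_{j+1}-P_j=\Op_{\delta(j)}[\psi]$, where $\psi=D_0\cdots D_B\phi_0-\phi_0$. This function is even and has integral $0$, so its moments of orders $0$ and $1$ vanish. Consequently $\psi=\sum_{k,l}\partial_k\partial_l\psi_{kl}$ with $\psi_{kl}\in C_0^\infty(\{|t|<a_1\})$. In particular,
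\[
\psi=\sum_{b\le B}\partial_b^2\psi_{bb}+\text{mixed}.
\]
Define
\[
\phi(t,x)=-\sum_{b\le B}w_b(x)^{-1}\partial_b\psi_{bb}(t),\qquad H_j=\Op_{\delta(j)}[\phi].
\]
By \eqref{EqnXomega} and \eqref{EqnDiffOp}, the operator $2^{-j}X_\omega H_j$ is $\Op_{\delta(j)}$ of the function
\[
\sum_{b\le B}w_bZ_b\phi-\sum_{b\le B}\sum_l\partial_l(w_bV_{bl}\phi).
\]
Every component of $\delta(j)$ is at most $2^{-j}$, so the first sum is $2^{-j}$ times a bump. In the second sum, the terms with $l>B$ are mixed. In the terms with $l\le B$ we may replace $V_{bl}$ by its value at $\delta=0$, at the cost of $2^{-j}$ times a bump. By Lemma \ref{LemCalculus}, what remains is
\[
-\sum_{b\le B}w_b\partial_b\phi=\sum_{b\le B}\partial_b^2\psi_{bb}+\sum_{b\ne b'}\frac{w_b}{w_{b'}}\,\partial_b\partial_{b'}\psi_{b'b'}=\psi+\text{mixed}.\qedhere
\]
\end{proof}

We next smooth the averages in \eqref{EqnMain}. Let $Q=\sum_k|d_k|_1$, and put
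\[
\chi(\tau)=C_0\,(h_1^2-\tau^2)_+^{2Q+1},\qquad A_J^\omega f(x)=\int f(e^{2^{-J}\tau X_\omega}x)\,\chi(\tau)\,d\tau\qquad(J\in\N),
\]
where $C_0$ makes $\int\chi=1$. We choose $h_1>0$ so small that flowing for a time at most $h_1$ maps $U$ into $U_1$, and that $h_1\sup|w_b|\le h_0/2$ for all $b$. Since $a_1\le h_0/2$, it follows from \eqref{EqnXomega} that, for $x\in U$,
\begin{equation}\label{EqnClose}
\Phi_{\delta(J)}\big(t,\,e^{2^{-J}\tau X_\omega}x\big)\ \text{ is $\delta(J)$-close to $x$}\qquad(|\tau|\le h_1,\ |t|\le a_1).
\end{equation}

Fix a large integer $j_1$, on which no constant will depend, and define
\[
F^{i,\sigma}f=1_{U_2}\sum_{0\le j<j_1}E_jf.
\]

\begin{prop}\label{PropPointwise}
For every $\theta>0$ there is $C_\theta$ such that, for $f\in C_0^\infty$, $x\in U$, and $J<j_1$,
\[
|A_J^\omega P_{j_1}f|\le A_J^\omega|F^{i,\sigma}f|+\theta\,A_J^\omega\sS f+C\,\sS(F^{i,\sigma}f)+C\,\sS\sS f+C_\theta\,\sS f.
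\]
\end{prop}

\begin{proof}
Write $F=F^{i,\sigma}$ and $g=P_0f+\sum_{j<J}R_jf$. Summing \eqref{EqnIdentity}, we get, on $U_2$,
\begin{equation}\label{EqnSplit}
P_{j_1}f=Ff+g+\sum_{J\le j<j_1}R_jf.
\end{equation}
The term $Ff$ contributes at most $A_J^\omega|Ff|$. Below, $y$ denotes a point $e^{2^{-J}\tau X_\omega}x$ with $|\tau|\le h_1$.

\emph{The terms with $j\ge J$.} Put $\ell=j-J$, and let $H$ be $H_j$ or $H_j'$. We have the two bounds
\begin{equation}\label{EqnTwoBounds}
|Hf(y)|\lesssim\sS f(y),\qquad |Hf(y)|\lesssim2^{Q\ell}\sS f(x).
\end{equation}
The first is immediate. For the second, note that $\Phi_{\delta(j)}(t,\cdot)=\Phi_{\delta(J)}(t',\cdot)$ with $t'_k=2^{-\ell|d_k|_1}t_k$. Change variables, and apply Lemma \ref{LemTransport} and \eqref{EqnClose}.

An integration by parts in $\tau$ gives
\[
A_J^\omega(2^{-j}X_\omega H_jf)(x)=-2^{-\ell}\int H_jf(e^{2^{-J}\tau X_\omega}x)\,\chi'(\tau)\,d\tau.
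\]
Comparing $h_1^2-\tau^2$ with $2^{-\ell/2}$, we see that $|\chi'|\lesssim2^{\ell/2}\chi+2^{-Q\ell}$ on $[-h_1,h_1]$. Together with \eqref{EqnTwoBounds} and $2^{-j}\le2^{-\ell}$, this yields
\[
|A_J^\omega R_jf(x)|\lesssim2^{-\ell/2}\min\big\{A_J^\omega\sS f(x),\ 2^{Q\ell}\sS f(x)\big\}+2^{-\ell}\sS f(x).
\]
Use the second entry of the minimum for $\ell\le\ell_0$ and the first for $\ell>\ell_0$. If $\ell_0=\ell_0(\theta)$ is large, the sum over $\ell$ is at most $\theta A_J^\omega\sS f(x)+C_\theta\sS f(x)$.

\emph{The term $g$.} We bound $g(y)$ pointwise, writing $g=(g-P_Jg)+P_Jg$.

Each summand of $g$ has the form $G=\Op_{\delta(j)}[\text{bump}]f$ with $j\le J$, and each $j$ occurs at most twice. For $|t|\le a_1$,
\[
G(\Phi_{\delta(J)}(t,y))-G(y)=\int_0^1\sum_kt_k\,2^{-(J-j)|d_k|_1}\big(\delta(j)^{d_k}W_kG\big)(\Phi_{\delta(J)}(ht,y))\,dh.
\]
By \eqref{EqnDiffOp}, $\delta(j)^{d_k}W_kG$ again has the form $\Op_{\delta(j)}[\text{bump}]f$. By \eqref{EqnClose}, it is evaluated at points which are $\delta(J)$-close, and hence $\delta(j)$-close, to $x$. So \eqref{EqnHarnack} bounds the expression above by $C2^{j-J}\sS f(x)$. Integrating against $\phi_0$ and summing in $j$, we find
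\[
|g(y)-P_Jg(y)|\lesssim\sS f(x).
\]

For the other part, \eqref{EqnSplit} gives
\[
P_Jg=P_JP_{j_1}f-P_JFf-\sum_{J\le j<j_1}P_JR_jf.
\]
By \eqref{EqnHarnack}, the first two terms are bounded at $y$ by $C\sS\sS f(x)$ and $C\sS(Ff)(x)$. Next, \eqref{EqnXomega} at the scale $J$ and the second formula in \eqref{EqnDiffOp} show that
\[
P_J\,2^{-j}X_\omega=2^{J-j}\Op_{\delta(J)}[\text{bump}].
\]
Since $|H_jf|+|H_j'f|\lesssim\sS f$ on $U_2$, another use of \eqref{EqnHarnack} gives $|P_JR_jf(y)|\lesssim2^{J-j}\sS\sS f(x)$. We sum in $j$, and then integrate the resulting bound for $g(y)$ against $\chi$.
\end{proof}

\section{The maximal result (Theorem \ref{ThmSufficient})}\label{SecMaximal}

Define
\[
M_\Omega f=\sup_{\omega\in\Omega}\ \sup_{J\in\N}A_J^\omega|f|.
\]
With $r_0=h_1/2$, we have $\sM_\Omega f\lesssim M_\Omega f$ on $U$. The case $p=\infty$ is trivial, so by interpolation we may fix $1<p\le2$. Let $\fN(\Omega)$ be the norm of $M_\Omega$ from $L^p(\R^n)$ to $L^p(U)$.

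For a single vector field, $\fN(\{\omega\})\lesssim1$. Indeed, the maps $e^{tX_\omega}$ have Jacobians comparable to $1$ for small $t$, so this follows from the Hardy-Littlewood theorem on each integral curve. In particular $\fN(\Omega)<\infty$ when $\Omega$ is finite.

\begin{prop}\label{PropStep}
Let $\Omega\subset I$ be finite, and let $\Omega_i^\pm$ be its pieces with respect to any center $c\in I$. Then
\[
\fN(\Omega)\lesssim1+\sup_{i,\pm}\fN(\Omega_i^\pm).
\]
\end{prop}

\begin{proof}
The point $c$ and the two signs can be treated separately. We assume that $\Omega=\bigcup_i\Omega_i$ with $\Omega_i=\Omega_i^+$; the other sign is handled in the same way. Only those $i$ with $\Omega_i\ne\emptyset$ are considered, and they satisfy $2^{-i}\le|I|$. Write $\fN=\fN(\Omega)$ and $\fN_1=\sup_i\fN(\Omega_i)$.

Let $f\in C_0^\infty$, $f\ge0$, and put
\[
g_i=|F^{i,1}f|+\int_1^2|\partial_\sigma F^{i,\sigma}f|\,d\sigma,\qquad G=\Big(\sum_ig_i^2\Big)^{1/2}.
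\]
Then $|F^{i,\sigma}f|\le g_i\le G$ for $1\le\sigma\le2$. Propositions \ref{PropIdentity} and \ref{PropSquare}, with Minkowski's inequality, give
\begin{equation}\label{EqnG}
\|G\|_{L^p}\lesssim\|f\|_{L^p}.
\end{equation}
By Proposition \ref{PropPointwise}, for every $\omega\in\Omega$ and $J<j_1$,
\begin{equation}\label{EqnAll}
|A_J^\omega P_{j_1}f|\le\sup_iM_{\Omega_i}g_i+\theta M_\Omega\sS f+C\sS G+C\sS\sS f+C_\theta\sS f,
\end{equation}
where $P_{j_1}$ is formed with the index $i$ for which $\omega\in\Omega_i$.

To estimate the first term, let $g_i'=g_i1_{\{g_i>\theta G\}}$, so that $g_i\le\theta G+g_i'$. Because $p\le2$, we have $\sum_i(g_i')^p\le\theta^{p-2}G^p$. Therefore
\begin{align*}
\Big\|\sup_iM_{\Omega_i}g_i\Big\|_{L^p(U)}&\le\theta\|M_\Omega G\|_{L^p(U)}+\Big(\sum_i\|M_{\Omega_i}g_i'\|_{L^p(U)}^p\Big)^{1/p}\\
&\le\big(\theta\,\fN+\theta^{1-2/p}\,\fN_1\big)\|G\|_{L^p}.
\end{align*}

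In \eqref{EqnAll}, take the supremum over $\omega\in\Omega$ and $J\le J_1$, where $J_1<j_1$, and then take $L^p(U)$ norms. Use \eqref{EqnG} and Theorem \ref{ThmSS}(i). Letting $j_1\to\infty$ and then $J_1\to\infty$, we obtain a bound for $\|M_\Omega f\|_{L^p(U)}$. Since $\fN<\infty$, density then gives
\[
\fN\le C\theta\,\fN+C_\theta'(1+\fN_1),
\]
with $C$ independent of $\theta$. We choose $\theta=1/(2C)$ and absorb the first term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSufficient}]
Let $\fN_D$ be the supremum of $\fN(\Omega)$ over finite sets $\Omega\subset I$ of order $D$. We know that $\fN_0\lesssim1$.

Let $\Omega$ be finite of order $D\ge1$, with center $c$. If $c\notin I$, replace $c$ by the nearest endpoint of $I$. On each new piece, the distance to the old center varies by a factor less than $2$. So each new piece lies in the union of at most two old ones. In either case, Proposition \ref{PropStep} gives $\fN_D\le C(1+2\fN_{D-1})$, and hence $\fN_D\le C_p^{D+1}$.

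A general set of order $D$ is countable, and the theorem follows by monotone convergence.
\end{proof}

\section{Proof of Theorem \ref{ThmNecessary}}\label{SecNecessity}

\subsection{A construction in the plane}

\begin{lemma}\label{LemKakeya}
For every $\Lambda$ there are $N$ and $\eta$ with the following property. If $\Theta\subset\R$ is an $\eta$-tree of height $N$, there are a compact set $E\subset\R^2$ and a bounded Borel set $G\subset\R^2$ with $|G|\ge\Lambda|E|>0$, such that for each $z\in G$ there is $\vartheta\in\Theta$ with
\begin{equation}\label{EqnReach}
|\{\tau\in[-2,2]:z+\tau(1,\vartheta)\in E\}|\ge1.
\end{equation}
\end{lemma}

\begin{proof}
The nodes of $\Theta$ are $\Theta$ itself, its children, their children, and so on. For each node with children $A,A'$, pick $\vartheta_A\in A$ and $\vartheta_{A'}\in A'$. Tile $\R$ by intervals of length $|\vartheta_A-\vartheta_{A'}|$, translate the tiling uniformly at random, and label each tile $A$ or $A'$ by tossing a fair coin. All these choices are independent.

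Given $y\in\R$, start at the root. At each node, pass to the child which labels the tile containing $y$. This ends at a slope $\vartheta(y)\in\Theta$. Let $K$ be the union of the lines $x\mapsto(x,y+x\vartheta(y))$, $y\in\R$. It is a locally finite union of strips.

Fix a point $(x,y)$ with $0\le x\le2$. It lies in $K$ if and only if $\vartheta(y-x\vartheta)=\vartheta$ for some $\vartheta\in\Theta$. Call a child $A$ \emph{open} if, in the tiling of its parent, the tile containing $y-x\vartheta_A$ has label $A$. For $\vartheta\in A$, the points $y-x\vartheta$ and $y-x\vartheta_A$ lie in different tiles with probability at most $2\eta$. So, outside an event of probability at most $2\eta N2^N$, the point $(x,y)$ lies in $K$ exactly when there is an open path from the root to a leaf. We take $\eta$ so small that $2\eta N2^N\le1/N$.

Let $p_N(x)$ be the probability of an open path, and put $m=\min(x,1)$. At a given node, the points $y-x\vartheta_A$ and $y-x\vartheta_{A'}$ lie in the same tile with probability $1-m$, and then exactly one child is open. Otherwise the two children are open independently, each with probability $1/2$. Hence $p_0=1$ and
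\[
p_{k+1}=(1-m)p_k+m\big(1-(1-p_k/2)^2\big)=p_k-\tfrac m4p_k^2.
\]
It follows that $m/4\le p_{k+1}^{-1}-p_k^{-1}\le m/3$. Therefore
\[
p_N(x)\le\frac4N\quad(1\le x\le2),\qquad\int_0^1p_N(x)\,dx\ge\frac3N\log\Big(1+\frac N3\Big).
\]

Take $L>2\max_{\vartheta\in\Theta}|\vartheta|$. Let $G=K\cap([0,1]\times[-L,L])$, and let $E$ be the closure of $K\cap([1,2]\times[-2L,2L])$. Then \eqref{EqnReach} holds, and $|E|>0$. The expectation of $|E|$ is at most $20L/N$, while that of $|G|$ is at least $2L(3\log(1+N/3)-1)/N$. For $N$ large, some realization has $|G|\ge\Lambda|E|$.
\end{proof}

\subsection{Reduction to the plane}

Suppose that the family turns, and that $\|\sM_\Omega f\|_{L^p(U)}\le\fN\|f\|_{L^p}$ for all continuous, compactly supported $f$, where $p<\infty$. By analyticity there is $x_0\in U$ for which the vectors $v(\omega)=X(x_0,\omega)$, $\omega\in I$, are not all parallel. Choose linear coordinates in which two of them are the first two basis vectors. Then $\varphi=v_2/v_1$ is a nonconstant meromorphic function near $I$.

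Apply the assumed inequality to $g((\cdot-x_0)/\lambda)$, and let $\lambda\to0$. We have
\[
\lambda^{-1}\big(e^{\lambda tX_\omega}(x_0+\lambda z)-x_0\big)\longrightarrow z+tv(\omega)
\]
locally uniformly. By Fatou's lemma, the bound $\fN$ holds for the maximal function over segments of all lengths in the constant directions $v(\omega)$, $\omega\in\Omega$. Now take $g(z)=g_0(z_1,z_2)h(z_3/R,\dots,z_n/R)$ and let $R\to\infty$. For every finite set $\Theta\subseteq\varphi(\Omega\cap\{v_1\ne0\})$ we obtain
\[
\Big\|\max_{\vartheta\in\Theta}\frac14\int_{-2}^2|g_0(\cdot+\tau(1,\vartheta))|\,d\tau\Big\|_{L^p(\R^2)}\le\fN\|g_0\|_{L^p(\R^2)}.
\]
If $\Theta$ is a tree as in Lemma \ref{LemKakeya}, choose a continuous $g_0\ge1_E$ with $\|g_0\|_p^p\le2|E|$. This gives $\Lambda\le2(4\fN)^p$.

To reach a contradiction, it remains to show that $\varphi(\Omega\cap\{v_1\neq 0\})$ contains $\eta$-trees of height $N$ for all $\eta$ and $N$. Let $\Sigma\subset I$ be a nonempty finite set containing the zeros of $v_1$ and of $\varphi'$. Then $|\varphi''/\varphi'|\le C/\dist(\cdot,\Sigma)$ on $I\setminus\Sigma$. So $|\varphi'|$ varies by a factor at most $e^C$ on any interval $L\subseteq I$ with $\dist(L,\Sigma)>|L|$. For small $\eta$, $\varphi$ therefore maps each $\eta$-tree in such an interval to an $e^C\eta$-tree.

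By Lemma \ref{LemDichotomy}, $\Omega$ contains an $\eta$-tree of height $N+m$, where $2^m>\#\Sigma$. Consider the convex hulls of its $2^m$ nodes of height $N$. Since $\eta<1/2$, the concentric triples of these hulls are pairwise disjoint, and so one of them misses $\Sigma$. The image of that node is the tree we need. \qed

\section{Smooth vector fields (Theorem \ref{ThmSmooth})}\label{SecSmooth}

The idea is to add oscillating terms to $X$, each of which is felt by only one of the flows. Write points of $\R^4$ as $(x,z)\in\R^2\times\R^2$. Fix a smooth function $\rho$ of period $1$ and mean $0$, with $\rho=1$ on $[0,1/2]$.

For each $m\ge1$, take a tree $\Theta_m$ and sets $E_m,G_m$ as in Lemma \ref{LemKakeya}, with $\Lambda=m$. Let $\widetilde E_m$ be a bounded open neighborhood of $E_m$ with $|\widetilde E_m|\le2|E_m|$. Since $\Omega$ is infinite, we may assign distinct points $\omega_\vartheta\in\Omega$ to the slopes $\vartheta\in\Theta_m$.

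Choose squares $Q_m$ in the $x$-plane which converge to the origin and whose dilates $5Q_m$ are disjoint. Let $\zeta_m\in C_0^\infty(5Q_m)$ equal $1$ on $3Q_m$. Choose $r_m\to0$ so that $x+t(1,\omega)\in3Q_m$ whenever $x\in Q_m$, $|t|\le2r_m$, and $\omega\in\Omega$. Define $Y=\partial_{x_2}$ and
\[
X=\partial_{x_1}+\sum_m\frac{\epsilon_m}{r_m}\,\zeta_m(x)\sum_{\vartheta\in\Theta_m}\rho\big(\lambda_m(x_2-\omega_\vartheta x_1)\big)\,(\partial_{z_1}+\vartheta\,\partial_{z_2}),
\]
with $\lambda_m,\epsilon_m>0$ to be chosen. Both vector fields are divergence free.

Fix $\vartheta\in\Theta_m$, and start the flow of $X+\omega_\vartheta Y$ at a point $(x,z)$ with
\begin{equation}\label{EqnResonant}
x\in Q_m,\qquad\rho\big(\lambda_m(x_2-\omega_\vartheta x_1)\big)=1.
\end{equation}
Along the flow, the factor $\rho$ belonging to $\vartheta$ stays equal to $1$. Each of the other factors is periodic in time, with mean $0$ and period $O_m(\lambda_m^{-1})$. Hence at time $r_m\tau$, $|\tau|\le2$, the second component of the flow is
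\[
z+\epsilon_m\big(\tau(1,\vartheta)+O_m(\lambda_m^{-1})\big),
\]
where the error term does not depend on $\epsilon_m$.

First choose $\lambda_m$ so large that this error is smaller than the distance from $E_m$ to the complement of $\widetilde E_m$, and that for each $\vartheta$ the condition \eqref{EqnResonant} holds on at least a third of $Q_m$. Then choose $\epsilon_m$ so small that the $m$th term of $X$ has $C^m$ norm at most $2^{-m}$, and that $\epsilon_mG_m$ lies within $1/m$ of the origin. Thus $X$ is $C^\infty$.

Let $f_m$ be the characteristic function of $3Q_m\times\epsilon_m\widetilde E_m$, so that
\[
\|f_m\|_p^p\le18\,\epsilon_m^2|Q_m||E_m|.
\]
For $m$ large we have $2r_m\le r_0$ and $Q_m\times\epsilon_mG_m\subset U$. If $z\in\epsilon_mG_m$, then \eqref{EqnReach} shows that $\sM_\Omega f_m(x,z)\ge1/4$ for at least a third of the points $x\in Q_m$. Hence
\[
\|\sM_\Omega f_m\|_{L^p(U)}^p\ge\tfrac13\,4^{-p}\,m\,\epsilon_m^2|Q_m||E_m|.
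\]
Letting $m\to\infty$ proves the theorem. \qed

\section{Some comments on the scope of the method}\label{SecComments}

In the proof of Theorem \ref{ThmSufficient}, analyticity was used only in Lemma \ref{LemNoether}. The theorem therefore holds for any $C^\infty$ family which satisfies the conclusions of that lemma, with $C^\infty$ coefficients, near each point of $\{0\}\times I$. Theorem \ref{ThmSmooth} shows that some hypothesis of this kind is needed, even for $\Omega=\{2^{-k}:k\in\N\}$.

We used that $\omega$ is a single real parameter at one point: in Proposition \ref{PropSquare}, two components of $\kappa(i,j)$ determine all the others. For families $\sum_b\omega_bY_b$, with $\omega$ in a lacunary subset of $\R^m$ in the sense of \cite{PR}, the remaining components are free. Cancellation in two indices then no longer gives a square function estimate, and we have not proved the corresponding theorem.

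Finally, the integration by parts in Proposition \ref{PropPointwise} relies on the curves being integral curves of $X_\omega$. The straight segments $t\mapsto x+tX(x,\omega)$, and more general real analytic curves depending on $\omega$, are not covered here.

\begin{thebibliography}{CNSW}

\bibitem[Alf]{Alf} A. Alfonseca, \emph{Strong type inequalities and an almost-orthogonality principle for families of maximal operators along directions in $\R^2$}, J. London Math. Soc. \textbf{67} (2003).

\bibitem[Bat]{Bat} M. Bateman, \emph{Kakeya sets and directional maximal operators in the plane}, Duke Math. J. \textbf{147} (2009).

\bibitem[BK]{BK} M. Bateman and N. H. Katz, \emph{Kakeya sets in Cantor directions}, Math. Res. Lett. \textbf{15} (2008).

\bibitem[Car]{Car} A. Carbery, \emph{Differentiation in lacunary directions and an extension of the Marcinkiewicz multiplier theorem}, Ann. Inst. Fourier \textbf{38} (1988).

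\bibitem[Chr]{Chr} M. Christ, \emph{The strong maximal function on a nilpotent group}, Trans. Amer. Math. Soc. \textbf{331} (1992).

\bibitem[CNSW]{CNSW} M. Christ, A. Nagel, E. M. Stein, and S. Wainger, \emph{Singular and maximal Radon transforms: analysis and geometry}, Ann. of Math. \textbf{150} (1999).

\bibitem[DPP]{DPP} F. Di Plinio and I. Parissis, \emph{Maximal directional singular integrals}, arXiv:2610.02483.

\bibitem[Lon]{Long} Z. Long, \emph{Zygmund's differentiation conjecture and directional Hilbert transforms}, arXiv:2612.22769.

\bibitem[NSW]{NSW} A. Nagel, E. M. Stein, and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. \textbf{75} (1978).

\bibitem[OAI]{OAI} OpenAI, \emph{A uniform Hilbert transform estimate for Lipschitz directions}, preprint, 2026, github.com/openai/math.

\bibitem[PR]{PR} J. Parcet and K. M. Rogers, \emph{Directional maximal operators and lacunarity in higher dimensions}, Amer. J. Math. \textbf{137} (2015).

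\bibitem[SjSj]{SjSj} P. Sj\"ogren and P. Sj\"olin, \emph{Littlewood-Paley decompositions and Fourier multipliers with singularities on certain sets}, Ann. Inst. Fourier \textbf{31} (1981).

\bibitem[SS2]{SS2} E. M. Stein and B. Street, \emph{Multi-parameter singular Radon transforms II: the $L^p$ theory}, arXiv:1105.4590.

\bibitem[SS3]{SS3} E. M. Stein and B. Street, \emph{Multi-parameter singular Radon transforms III: real analytic surfaces}, arXiv:1105.4589.

\bibitem[Str]{Str} B. Street, \emph{Multi-parameter singular integrals}, Annals of Mathematics Studies, vol. 189, Princeton University Press, 2014.

\end{thebibliography}

\end{document}
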